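\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bv}{\mathbf v}
\newcommand{\wT}{\widetilde T}
\newcommand{\wI}{\widetilde I}
\newcommand{\Tf}{T_{\rm fl}}
\newcommand{\ff}{{\rm ff}}
\newcommand{\mhd}{{\rm mhd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{On the force-free limit of relativistic magnetohydrodynamics\\ and the nonlinear stability of rotating monopole magnetospheres}
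\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper justifies force-free electrodynamics as the high-magnetization limit of relativistic magnetohydrodynamics (RMHD), and proves that Michel's rotating monopole magnetosphere is nonlinearly asymptotically stable. Stability holds for three-dimensional perturbations of any size, for every subluminal rotation rate, and in a class of solutions that exist globally. The local energy of a localized perturbation decays at least like $t^{-2}$. The same is true of the outgoing Brennan--Gralla--Jacobson solutions, in flat space and outside a Schwarzschild star that is larger than its photon sphere. RMHD winds of magnetization $\sigma$ are shown to stay within $O(\sigma^{-1/2})$ of Michel's field, locally in space and in the long-time mean. The proofs are based on Wu and Tang's description of admissible RMHD states by linear inequalities with auxiliary variables. Here those variables are turned into fields on spacetime.
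\end{abstract}

\section{Introduction}

The subject of this paper is a relativistic plasma whose energy is mostly electromagnetic. On a spacetime with metric $g$ of signature $(-,+,+,+)$, the equations of ideal relativistic magnetohydrodynamics (RMHD) are
\begin{equation}\label{eq:rmhd}
\nabla_\mu(\rho V^\mu)=0,\qquad \nabla_\mu T^{\mu\nu}=0,\qquad dF=0,\qquad i_VF=0,
\end{equation}
where $T=Q[F]+\Tf$ and
\[
Q[F]_{\mu\nu}=F_{\mu\lambda}F_\nu{}^\lambda-\tfrac14g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta},\qquad
\Tf=(e+p)V\otimes V+pg .
\]
Here $F$ is the electromagnetic two-form, with electric and magnetic parts $\bE$ and $\bB$, and $V$ is the four-velocity. The rest-mass density, proper energy density and pressure are $\rho$, $e$ and $p$. Unless stated otherwise, the equation of state is only required to satisfy $0\le p\le e$.

Dropping the fluid gives force-free electrodynamics (FFE),
\begin{equation}\label{eq:ffe}
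\nabla_\mu Q[F]^{\mu\nu}=0,\qquad dF=0,\qquad F\wedge F=0 .
\end{equation}
This has been the standard model of pulsar and black hole magnetospheres since Refs.~\cite{GJ,BZ}; see Ref.~\cite{GrJa} for a review. Its basic exact solution is Michel's field \cite{Michel} outside a conducting star that rotates with angular velocity $\Omega$. In spherical coordinates $(R,\theta,\phi)$,
\begin{equation}\label{eq:michel}
\bB^*=\frac q{R^2}\,\mathbf e_R-\frac{q\Omega\sin\theta}{R}\,\mathbf e_\phi,\qquad
\bE^*=-\frac{q\Omega\sin\theta}{R}\,\mathbf e_\theta .
\end{equation}
It carries the luminosity $P=8\pi q^2\Omega^2/3$. With its sign reversed on one hemisphere, it is the usual model of a pulsar wind \cite{Bogovalov}. Lyutikov \cite{Lyutikov} and Brennan, Gralla and Jacobson \cite{BGJ} extended it to the Schwarzschild metric and to time-dependent, non-axisymmetric fields.

Two questions about this model have, to our knowledge, remained open. The first is whether solutions of \eqref{eq:rmhd} converge to solutions of \eqref{eq:ffe} as the magnetization grows. The limit was derived formally in Ref.~\cite{Komissarov}, and formal corrections to \eqref{eq:michel} were computed in Ref.~\cite{BKR}. Its mathematical status is questioned in Ref.~\cite{Andersson}. The available theory of \eqref{eq:ffe} gives local well-posedness while $|\bE|<|\bB|$ \cite{PM,CR}. That condition can be lost during the evolution, and how to continue afterwards is still under study \cite{Mizuno}.

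The second question is whether \eqref{eq:michel} and its generalizations are stable. Simulations reproduce Michel's field, see e.g.\ Ref.~\cite{Petri}. Yang and Zhang \cite{YZ} found no growing modes of the black hole monopole, to first order in the spin. Zhang, McWilliams and Pfeiffer \cite{ZMP} posed the stability problem for the family of Ref.~\cite{BGJ} and studied its ingoing members numerically. They noted that the mode analysis of Ref.~\cite{YZ} does not apply, since the current is not small, and regarded a rigorous proof as out of reach.

Our tool comes from numerical analysis. Wu and Tang \cite{WT1,WT2} showed that a conservative RMHD state $\mathbf U$ with positive density is admissible exactly when
\begin{equation}\label{eq:WT}
\mathbf U\cdot\mathbf n^*+p_m^*>0\qquad\text{for all }\bv^*,\bB^*\in\mathbb R^3,\ |\bv^*|<1 ,
\end{equation}
where $\mathbf n^*$ and $p_m^*$ are explicit functions of the auxiliary variables $\bv^*,\bB^*$. They also proved a flux version of \eqref{eq:WT}. It contains a leftover term $B_i(\bv^*\cdot\bB^*)$, whose sum over the boundary of a cell vanishes if $\bB$ is divergence-free. Ref.~\cite{WT2} shows that neither fact depends on the equation of state. The method is now called geometric quasilinearization \cite{WS}.

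In those papers the auxiliary variables are constants. We take for $\bB^*$ a force-free field and for $\bv^*$ a velocity of its field lines. Then \eqref{eq:WT} becomes a relative energy in the sense of Dafermos and DiPerna \cite{Dafermos,DiPerna}. The component of $\bv^*$ along $\bB^*$ is still free, and for the monopole it can be chosen so that the relative energy decreases. This gives the following results.
\begin{enumerate}
\item[(a)] On any background spacetime, weak RMHD solutions converge to a given $C^1$ magnetically dominated force-free field for as long as that field exists (Theorem \ref{thm:limit}). On the flat torus, smooth RMHD solutions have a lifespan that is uniform in the magnetization, and converge at first order (Theorem \ref{thm:smooth}).
\item[(b)] Michel's field and its outgoing generalizations attract all force-free solutions with the same boundary data and finite incoming energy (Theorems \ref{thm:stab} and \ref{thm:decay}). No smallness, symmetry or magnetic dominance is required of the perturbed solution. For rigid rotation, the force-free limit holds over infinite times in the mean (Corollary \ref{cor:wind}).
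\item[(c)] The force-free solutions in (b) exist globally, in a dissipative sense that has the weak--strong uniqueness property (Theorem \ref{thm:exist}).
\end{enumerate}
The results in (b) concern stars. They do not cover black holes.

Section \ref{sec:set} studies the admissible states and derives the relative energy inequality. Section \ref{sec:limit} treats the force-free limit and Section \ref{sec:mono} the monopole magnetospheres. Section \ref{sec:con} contains concluding remarks.

\section{Properties of the admissible state set}\label{sec:set}

\subsection{Notation and difficulties}

Let $\cM=[0,t_*)\times\Sigma$ be a smooth oriented spacetime with spacelike slices $\Sigma_t$ and future unit normal $N$. The lateral boundary $\Gamma=[0,t_*)\times\partial\Sigma$ is either empty or timelike, with inward unit normal $n$. Vectors and covectors are identified by $g$, and the zero vector counts as future causal. We write $X\cdot Y=g(X,Y)$ and $S:\nabla X=S^{\mu\nu}\nabla_\mu X_\nu$. For two-forms $F,G$ set
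\[
\langle F,G\rangle=\tfrac12F_{\alpha\beta}G^{\alpha\beta},\qquad
2Q[F,G]_{\mu\nu}=F_{\mu\lambda}G_\nu{}^\lambda+G_{\mu\lambda}F_\nu{}^\lambda-g_{\mu\nu}\langle F,G\rangle ,
\]
and define $I[F,G]$ by $F\wedge G=-2I[F,G]\,{\rm vol}$. Then $Q[F]=Q[F,F]$ and $I[F]:=I[F,F]=\bE\cdot\bB$. We put $|F|^2=|\bE|^2+|\bB|^2=2Q[F](N,N)$.

A form $F$ is called \emph{magnetically dominated} if $I[F]=0$ and $\langle F,F\rangle>0$. Its kernel is then a timelike two-plane. A closed $C^1$ form with current $J^\mu=\nabla_\nu F^{\mu\nu}$ satisfies
\begin{equation}\label{eq:lorentz}
\nabla^\mu Q[F]_{\mu\nu}=-F_{\nu\lambda}J^\lambda ,
\end{equation}
so the current of a force-free field lies in its kernel.

The force-free limit is singular, because the density, the entropy and the velocity along $\bB$ disappear from the equations. Solutions may also contain shocks and current sheets, and $Q[F]$ is not weakly continuous. We therefore work with the pair $(F,T)$, in which the differential equations are linear, and put all nonlinearity into a pointwise constraint.

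\subsection{Equivalent definition and convexity}

At a point of $\cM$, let $\cC_\ff$ be the closed convex cone generated by the pairs $(Q[G],I[G])$, where $G$ is any two-form. Let $\cC_\mhd$ be the closed convex cone generated by $\cC_\ff$ and the pairs $(\Tf,0)$ with $0\le p\le e$. Both cones are Lorentz invariant. Their generators satisfy the dominant energy condition. Hence every $(S,\iota)\in\cC_\mhd$ satisfies
\begin{equation}\label{eq:dec}
S(Y,Z)\ge0\ \text{ for future causal }Y,Z,\qquad |S_{\mu\nu}|\le S(N,N),\qquad |\iota|\le S(N,N),
\end{equation}
in any orthonormal frame containing $N$. On $\cC_\ff$ the tensor $S$ is also trace-free.

For either cone $\cC$, the corresponding admissible state set is
\[
\cG=\{(F,T):\ (T-Q[F],\,-I[F])\in\cC\}.
\]
RMHD states belong to $\cG_\mhd$. Force-free states $(F,Q[F])$, with $I[F]=0$, belong to $\cG_\ff\subset\cG_\mhd$. If $F\in L^2_{\rm loc}$ and $T$ is a Radon measure, we say that $(F,T)$ is $\cG$-valued when the measure $(T-Q[F],-I[F])$ is $\cC$-valued.

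\begin{lemma}[Equivalent definition]\label{lem:gql}
For an auxiliary two-form $F^*$, put
\[
\wT=T-2Q[F,F^*]+Q[F^*],\qquad \wI=-2I[F,F^*]+I[F^*].
\]
Then $(F,T)\in\cG$ if and only if $(\wT,\wI)\in\cC$ for every $F^*$. The set $\cG$ is convex. If $\cG$-valued pairs satisfy $F_m\rightharpoonup F$ in $L^2_{\rm loc}$ and $T_m\rightharpoonup T$ as measures, then $(F,T)$ is $\cG$-valued.
\end{lemma}

\begin{proof}
By bilinearity,
\begin{equation}\label{eq:split}
(\wT,\wI)=(T-Q[F],-I[F])+(Q[F-F^*],I[F-F^*]).
\end{equation}
This gives one implication, and the choice $F^*=F$ gives the other. For fixed $F^*$ the pair $(\wT,\wI)$ is affine in $(F,T)$, so $\cG$ is convex. For the last claim, take the limit $F$ as the auxiliary form. The $\cC$-valued measures $(\wT_m,\wI_m)$ converge weakly to $(T-Q[F],-I[F])$, and $\cC$ is an intersection of closed half-spaces.
\end{proof}

\begin{lemma}\label{lem:flux}
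Let $i_XF^*=0$ and $\Theta^{\mu\alpha\beta}=X^\mu F^{*\alpha\beta}+X^\alpha F^{*\beta\mu}+X^\beta F^{*\mu\alpha}$. Then every two-form $G$ satisfies
\begin{equation}\label{eq:flux}
2Q[G,F^*]^{\mu\nu}X_\nu=-\tfrac12\Theta^{\mu\alpha\beta}G_{\alpha\beta}.
\end{equation}
In particular, $Q[G,F^*](\nu,X)=0$ if $G$ has zero pullback to a hypersurface with unit normal $\nu$.
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:flux} equal $F^{*\mu\lambda}X^\nu G_{\nu\lambda}-X^\mu\langle G,F^*\rangle$. The last claim holds because $\Theta$ is totally antisymmetric.
\end{proof}

\begin{remark}
In Minkowski space take $X=(1,\bv^*)$ and $\bE^*=-\bv^*\times\bB^*$. With $D=\rho V^0$, one finds
\[
\wT(N,X)=\mathbf U\cdot\mathbf n^*+p_m^*+D\sqrt{1-|\bv^*|^2}.
\]
Thus Lemma \ref{lem:gql} is a covariant form of \eqref{eq:WT} without the rest-mass term. The term $B_i(\bv^*\cdot\bB^*)$ of Refs.~\cite{WT1,WT2} is the contribution of the purely spatial component of $\Theta$ to \eqref{eq:flux}. The scalar $\wI$ is needed here because $F^*$ will carry a current.
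\end{remark}

\subsection{Dissipative solutions}

When present, $\Gamma$ is the surface of a moving conductor. We prescribe there a smooth magnetically dominated form $F^b$ whose pullback to $\Gamma$ is nowhere zero. We assume $i_KF^b=0$ for a smooth future timelike field $K$ tangent to $\Gamma$, which is the velocity of the surface. The \emph{conductor condition} says that $F$ and $F^b$ have the same pullback to $\Gamma$. It fixes the normal magnetic field and the tangential electric field.

A vector field $X$ is called \emph{allowed} if, on $\Gamma$, it is future causal and satisfies $i_XF^b=0$ and $X\cdot n\ge0$.

\begin{definition}\label{def:sol}
Let $(F^0,T^0)\in L^2_{\rm loc}\times L^1_{\rm loc}$ be $\cG$-valued data on $\Sigma_0$, and let $0\le j\in L^1_{\rm loc}(\Gamma)$. A $\cG$-valued pair $(F,T)$ on $\cM$ is a \emph{dissipative solution} if
\begin{align}
\int_\cM F_{\alpha\beta}\nabla_\mu\Theta^{\mu\alpha\beta}
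&=\int_{\Sigma_0}N_\mu\Theta^{\mu\alpha\beta}F^0_{\alpha\beta}-\int_\Gamma n_\mu\Theta^{\mu\alpha\beta}F^b_{\alpha\beta},\label{eq:wF}\\
\int_\cM T:\nabla X
&\le\int_{\Sigma_0}T^0(N,X)-\int_\Gamma Q[F^b](n,X)+2\int_\Gamma j\,|X\cdot N|\label{eq:wT}
\end{align}
for all totally antisymmetric $\Theta\in C^1_c(\cM)$ and all allowed $X\in C^1_c(\cM)$. We speak of a dissipative \emph{RMHD} solution if $\cG=\cG_\mhd$, and of a dissipative \emph{force-free} solution if $\cG=\cG_\ff$ and $j=0$.
\end{definition}

If $X$ vanishes on $\Gamma$, then $-X$ is also allowed and \eqref{eq:wT} is an equality. So $dF=0$ and $\nabla_\mu T^{\mu\nu}=0$ in the interior. In the force-free case, $T-Q[F]$ records energy that has passed into radiation or unresolved oscillations. The notion is modeled on the measure-valued solutions of Ref.~\cite{BDS}. The next lemma shows that it contains the usual solutions, and that $j$ is the energy flux of the matter leaving the conductor.

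\begin{lemma}\label{lem:bdry}
Consider a weak solution of \eqref{eq:rmhd} or \eqref{eq:ffe} with locally finite energy. If $\Gamma\neq\emptyset$, suppose that its unknowns have traces on $\Gamma$ for which the divergence theorem and the conductor condition hold. Then it is a dissipative solution, with $j=(e+p)|V\cdot N|(V\cdot n)_+$ for \eqref{eq:rmhd} and $j=0$ for \eqref{eq:ffe}.
\end{lemma}

\begin{proof}
Only the boundary term $-\int_\Gamma T(n,X)$ has to be estimated. On $\Gamma$ we have $F=F^b+n\wedge\xi$ with $\xi\cdot n=0$. Since $F\wedge F=F^b\wedge F^b=0$, we get $F^b\wedge n\wedge\xi=0$. Contracting with $K$ and using $F^b\wedge n\ne0$ gives
\begin{equation}\label{eq:xi}
\xi\cdot K=0,\qquad\text{hence}\qquad \xi\cdot\xi\ge0\quad\text{and}\quad i_KF=0 .
\end{equation}
For allowed $X$, Lemma \ref{lem:flux} removes the term linear in $\xi$, and
\begin{equation}\label{eq:Qb}
Q[F](n,X)=Q[F^b](n,X)+\tfrac12(X\cdot n)(\xi\cdot\xi)\ge Q[F^b](n,X).
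\end{equation}
Finally, $0\le-V\cdot X\le2|V\cdot N||X\cdot N|$ and $p\,X\cdot n\ge0$. Thus $\Tf(n,X)\ge-2j|X\cdot N|$.
\end{proof}

\subsection{Relative energy inequality}

From now on $F^*$ is a $C^1$ magnetically dominated solution of \eqref{eq:ffe} that satisfies the conductor condition, and $J^*$ is its current. Choose an oriented orthonormal frame in which $F^*=b\,e^2\wedge e^3$. Then $\ker F^*$ is spanned by $e_0,e_1$, and $-2I[G,F^*]=b\,G(e_0,e_1)$. Since $J^*\in\ker F^*$, every $X\in\ker F^*$ satisfies
\begin{equation}\label{eq:Lambda}
G(X,J^*)=-2\Lambda_XI[G,F^*]\quad\text{for all }G,\qquad \Lambda_X:=\frac{X^0J^{*1}-X^1J^{*0}}{b}.
\end{equation}
For a $C^1$ field $X$ in $\ker F^*$, define the linear functional
\[
\cD_X(S,\iota)=S:\nabla X+\Lambda_X\iota .
\]
For a scalar function $w$ it obeys
\begin{equation}\label{eq:prod}
\cD_{wX}(S,\iota)=w\cD_X(S,\iota)+S(\nabla w,X).
\end{equation}

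\begin{theorem}[Relative energy inequality]\label{thm:rel}
For every dissipative solution and every allowed $X\in C_c^1(\cM)$ with $i_XF^*=0$,
\begin{equation}\label{eq:rel}
\int_\cM\cD_X(\wT,\wI)\le\int_{\Sigma_0}\wT^0(N,X)+2\int_\Gamma j\,|X\cdot N| ,
\end{equation}
where $\wT^0$ is formed from the data $(F^0,T^0)$.
\end{theorem}

\begin{proof}
Let $\Theta$ be as in Lemma \ref{lem:flux}, and first let $G$ be smooth and closed. Take the divergence of \eqref{eq:flux}. On the left use the polarized form of \eqref{eq:lorentz} and $i_XF^*=0$. On the right use $\Theta^{\mu\alpha\beta}\nabla_\mu G_{\alpha\beta}=0$. The result is
\[
2Q[G,F^*]:\nabla X-G(X,J^*)=-\tfrac12G_{\alpha\beta}\nabla_\mu\Theta^{\mu\alpha\beta}.
\]
This identity contains no derivative of $G$, so it holds for every two-form. Take $G=F-F^*$, for which $G(X,J^*)=\Lambda_X\wI$ by \eqref{eq:Lambda}. Both $F$ and $F^*$ satisfy \eqref{eq:wF}, with the same term on $\Gamma$. Integrating and using \eqref{eq:flux} on $\Sigma_0$ gives
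\begin{equation}\label{eq:lin}
\int_\cM\big(2Q[G,F^*]:\nabla X-\Lambda_X\wI\big)=\int_{\Sigma_0}2Q[F^0-F^*,F^*](N,X).
\end{equation}

On $\Gamma$ write $F^*=F^b+n\wedge\xi$. Since $X$ annihilates both forms, $(X\cdot n)\xi=0$. Hence $Q[F^*](n,X)=Q[F^b](n,X)$ by \eqref{eq:Qb}, and
\begin{equation}\label{eq:ref}
\int_\cM Q[F^*]:\nabla X=\int_{\Sigma_0}Q[F^*](N,X)-\int_\Gamma Q[F^b](n,X).
\end{equation}
Subtract \eqref{eq:lin} and \eqref{eq:ref} from \eqref{eq:wT}, and note that $\wT=T-Q[F^*]-2Q[G,F^*]$.
\end{proof}

Fix $t_1<t_*$. A \emph{cutoff} is a $C^1$ function $w\ge0$ such that $\nabla w$ is future causal and $\operatorname{supp}w\cap\{t\le t_1\}$ is compact. Examples are $w=1$ when $\Sigma$ is compact, and, in Minkowski space, nonincreasing functions of $t+\sqrt{1+|x|^2}$ that vanish for large argument. Let $\cM_t$ and $\Gamma_t$ be the parts of $\cM$ and $\Gamma$ before time $t$.

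\begin{corollary}\label{cor:loc}
Let $w$ be a cutoff, and let $X$ be an allowed, future causal $C^1$ field in $\ker F^*$. Suppose that $\cD_X\ge0$ on $\cC$ at each point of $\operatorname{supp}w\cap\{t\le t_1\}$. Then for a.e.\ $t<t_1$,
\begin{equation}\label{eq:loc}
\int_{\Sigma_t}w\wT(N,X)+\int_{\cM_t}w\cD_X(\wT,\wI)\le\int_{\Sigma_0}w\wT^0(N,X)+2\int_{\Gamma_t}wj\,|X\cdot N| .
\end{equation}
\end{corollary}

\begin{proof}
Apply \eqref{eq:rel} to $\varphi(t)wX$, where $\varphi\ge0$ is nonincreasing and vanishes for $t\ge t_1$. By \eqref{eq:prod}, \eqref{eq:dec} and Lemma \ref{lem:gql},
\[
\cD_{\varphi wX}(\wT,\wI)\ge\varphi w\cD_X(\wT,\wI)+|\varphi'|\,|\nabla t|\,w\wT(N,X),
\]
and both terms on the right are nonnegative. It follows that the time marginal of the measure $|\nabla t|w\wT(N,X)$ has a bounded density. This density is the meaning of the integral over $\Sigma_t$ when $T$ is not a function. Now let $\varphi$ tend to the indicator function of $[0,t]$ at a Lebesgue point.
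\end{proof}

\section{Force-free limit}\label{sec:limit}

To describe a strong field, write it as $\varepsilon^{-1/2}F$ and multiply the stress tensor by $\varepsilon$. This gives \eqref{eq:rmhd} with
\begin{equation}\label{eq:eps}
T=Q[F]+\varepsilon\Tf,\qquad 0<\varepsilon\le1 .
\end{equation}
The magnetization is of order $1/\varepsilon$. Such states lie in $\cG_\mhd$ for every $\varepsilon$.

\subsection{Weak solutions}

\begin{theorem}\label{thm:limit}
Let $w$ be a cutoff. There is a constant $C$, depending only on $g,F^*,K,w,t_1$, such that every dissipative RMHD solution satisfies
\[
\int_{\Sigma_t}w\Big(\tfrac12|F-F^*|^2+(T-Q[F])(N,N)\Big)
\le C\int_{\Sigma_0}w\Big(\tfrac12|F^0-F^*|^2+(T^0-Q[F^0])(N,N)\Big)+C\int_{\Gamma_t}wj
\]
for a.e.\ $t<t_1$.
\end{theorem}

\begin{proof}
Choose a smooth future timelike field that equals $K$ on $\Gamma$, and let $X_0$ be its orthogonal projection onto $\ker F^*$. Then $X_0$ is $C^1$ and future timelike. By \eqref{eq:xi} it equals $K$ on $\Gamma$, so it is allowed. For $X=e^{-kt}X_0$,
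\[
\cD_X(S,\iota)=e^{-kt}\big(\cD_{X_0}(S,\iota)+k|\nabla t|\,S(N,X_0)\big).
\]
On compact sets, \eqref{eq:dec} gives $|\cD_{X_0}(S,\iota)|\le CS(N,N)$ and shows that $S(N,X_0)$ is comparable to $S(N,N)$. Thus $\cD_X\ge0$ on $\cC_\mhd$ if $k$ is large. The claim follows from \eqref{eq:loc} and \eqref{eq:split}.
\end{proof}

Suppose that weak solutions $F^\varepsilon$ of \eqref{eq:rmhd}, \eqref{eq:eps} start from $F^*|_{\Sigma_0}$, that the initial energy of $\Tf$ is locally bounded uniformly in $\varepsilon$, and that $j=O(\varepsilon)$. The theorem then gives
\[
\|w^{1/2}(F^\varepsilon-F^*)\|_{L^2(\Sigma_t)}\le C\sqrt\varepsilon .
\]
The fluid may form shocks or vacuum, and no entropy condition is used. The theorem also gives weak--strong uniqueness: if the data are $(F^*,Q[F^*])$ and $j=0$, then $(F,T)=(F^*,Q[F^*])$ where $w>0$ and $t<t_1$.

\subsection{Smooth solutions}

We next show that the RMHD solutions exist on a common time interval. Let the spacetime be flat, with $\Sigma=\mathbb T^3$. Assume that the equation of state is smooth in $\rho$ and the specific entropy $s$, with temperature $\vartheta>0$. With $\beta=V/\vartheta$ and a suitable scalar $\alpha$, the Gibbs relation reads
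\begin{equation}\label{eq:gibbs}
\alpha\,d(\rho V^\mu)+\beta_\nu\,d\Tf^{\mu\nu}=-d(\rho sV^\mu).
\end{equation}
We make the standard assumption that $(\rho V^0,\Tf^{0\nu})$ are local coordinates for the fluid state, and that $-\rho sV^0$ has a positive definite Hessian in them. This expresses thermodynamic stability and a subluminal sound speed \cite{RS}.

\begin{theorem}\label{thm:smooth}
Fix smooth data $(F^0,\rho^0,s^0,V|_{t=0})$ in this range of states, with $i_VF^0=0$, $\dv\bB^0=0$ and $\bB^0$ nowhere zero. There are $t_1>0$ and $C$, independent of $\varepsilon\in(0,1]$, such that \eqref{eq:rmhd}, \eqref{eq:eps} has a smooth solution on $[0,t_1]$ and
\[
\sup_{t\le t_1}\|F^\varepsilon(t)-F^*(t)\|_{L^2}\le C\varepsilon .
\]
Here $F^*$ is the $C^1$ magnetically dominated solution of \eqref{eq:ffe} with data $F^0$.
\end{theorem}

\begin{proof}
\emph{Step 1: symmetric form.} We use Godunov's symmetrization \cite{Godunov} and keep track of its block structure. With $\mathbf b=\bB/|\bB|$, the map
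\[
F\mapsto\big(\mathbf b,\ \langle F,F\rangle^{-1/2}\bE+\mathbf b\log|\bB|\big)
\]
identifies the magnetically dominated forms with $S^2\times\mathbb R^3$, which is diffeomorphic to an open subset of $\mathbb R^5$. Call the resulting coordinates $y_1$. Put $y_2=(\rho,s,V\cdot\mathbf b)$ and $y=(y_1,y_2)$. The equations are
\begin{equation}\label{eq:cons}
\partial_\mu\big(\cF^\mu(y_1)+\varepsilon\cH^\mu(y)\big)=0,\qquad \partial_\mu\cB^\mu(y_1)=0,
\end{equation}
where $\cF^\mu=(0,Q[F]^{\mu\nu},{*F}^{\mu i})$, $\cH^\mu=(\rho V^\mu,\Tf^{\mu\nu},0)$ and $\cB^\mu={*F}^{\mu0}$.

Let $\Theta=\beta\wedge F$, and define the covector $h$ by $h_\nu\,{*G}^{\mu\nu}=\frac12\Theta^{\mu\kappa\lambda}G_{\kappa\lambda}$ for all $G$. Put $z=(\alpha,\beta_\nu,h_i)$. By \eqref{eq:flux} and \eqref{eq:gibbs}, the following identities hold on state space:
\begin{equation}\label{eq:forms}
z\cdot d\cF^\mu+h_0\,d\cB^\mu=0,\qquad z\cdot d\cH^\mu=-d(\rho sV^\mu).
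\end{equation}
Their exterior derivatives show that the matrices
\[
A^\mu=z_y^\top\cF^\mu_y+(h_0)_y^\top\cB^\mu_y,\qquad C^\mu=z_y^\top\cH^\mu_y
\]
are symmetric. The $y_2$-columns of $A^\mu$ vanish, so its $y_2$-rows vanish too.

Differentiate the first identity in \eqref{eq:forms}, with $\mu=0$, along a straight line with direction $y'$. Using \eqref{eq:flux} again, we obtain
\[
A^0(y',y')=-z\cdot(\cF^0)''=2Q[F'](\partial_t,\beta),
\]
which is positive if $y_1'\ne0$. By the Hessian assumption, $C^0\ge0$ and its block $C^0_{22}$ is positive definite. Therefore $(A^0+\varepsilon C^0)(y',y')$ is comparable to $|y_1'|^2+\varepsilon|y_2'|^2$, uniformly in $\varepsilon$ on compact sets of states.

By Ref.~\cite{Kato}, the symmetric hyperbolic system
\begin{equation}\label{eq:sym}
(A^\mu+\varepsilon C^\mu)\partial_\mu y=0
\end{equation}
has a smooth solution, which continues while it stays in a compact set of states and is bounded in $H^4$. The matrix $z_y$ is invertible, because $A^0+\varepsilon C^0=z_y^\top(\cF^0+\varepsilon\cH^0)_y$. So \eqref{eq:sym} is the first equation of \eqref{eq:cons} with a source proportional to $\dv\bB$. The divergence of its induction components is a linear homogeneous continuity equation for $\dv\bB$. Hence $\dv\bB=0$, and \eqref{eq:cons} holds.

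\emph{Step 2: uniform bounds.} The $y_2$-rows of \eqref{eq:sym} are
\begin{equation}\label{eq:y2}
C^\mu_{22}\partial_\mu y_2=-C^\mu_{21}\partial_\mu y_1 .
\end{equation}
Eliminate $\partial_ty_2$ from the other rows. The coefficient of $\partial_ty_1$ is then a Schur complement that is at least $A^0_{11}$. Thus
\begin{equation}\label{eq:dt}
\partial_ty_1=a_1\nabla y_1+\varepsilon a_2\nabla y_2,\qquad\partial_ty_2=a_3\nabla y,
\end{equation}
where $\nabla$ is the spatial gradient and the $a_i(y,\varepsilon)$ are smooth up to $\varepsilon=0$. Put
\[
\mathcal N=\|y_1\|_{H^4}+\|y_2\|_{H^3}+\sqrt\varepsilon\,\|y_2\|_{H^4}.
\]
While $y$ stays in a fixed compact neighborhood of the range of the data, let $O(1)$ denote a bound by a continuous function of $\mathcal N$ that does not depend on $\varepsilon$. By \eqref{eq:dt}, the quantities $\|\partial_\mu y\|_{L^\infty}$, $\|\partial_\mu y_1\|_{H^3}$ and $\sqrt\varepsilon\|\partial_\mu y_2\|_{H^3}$ are $O(1)$.

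Let $\partial^k$ be a spatial derivative of order at most four, and let $(f_1,f_2)=(A^\mu+\varepsilon C^\mu)\partial_\mu\partial^ky$. We compute $f_1$ by differentiating \eqref{eq:cons}, and $f_2$ by differentiating \eqref{eq:y2}:
\begin{align*}
f_1&=-z_{y_1}^\top\big([\partial^k,\cF^\mu_{y_1}]\partial_\mu y_1+\varepsilon[\partial^k,\cH^\mu_y]\partial_\mu y\big)-(h_0)_{y_1}^\top[\partial^k,\cB^\mu_{y_1}]\partial_\mu y_1,\\
f_2&=-\varepsilon[\partial^k,C^\mu_{21}]\partial_\mu y_1-\varepsilon[\partial^k,C^\mu_{22}]\partial_\mu y_2 .
\end{align*}
Since $\cF^\mu$ and $\cB^\mu$ do not depend on $y_2$, Moser's commutator estimate gives $\|f_1\|_{L^2}=O(1)$ and $\|f_2\|_{L^2}=\sqrt\varepsilon\,O(1)$. Since $A^\mu$ has only a $y_1y_1$-block, the usual energy identity yields
\[
\frac d{dt}\sum_{|k|\le4}\int(A^0+\varepsilon C^0)(\partial^ky,\partial^ky)=O(1).
\]
Next, \eqref{eq:y2} is symmetric hyperbolic in $y_2$, with a source that is $O(1)$ in $H^3$. So its $H^3$ energy also has derivative $O(1)$. The sum of the two energies is comparable to $\mathcal N^2$. A continuity argument now bounds $\mathcal N$, and keeps $y$ in the compact set, up to a time $t_1$ independent of $\varepsilon$.

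\emph{Step 3: convergence.} Along a subsequence $\varepsilon\to0$, the functions $y$ and $\nabla y_1$ converge uniformly. By \eqref{eq:dt}, so does $\partial_ty_1$. The limit of $y_1$ is a $C^1$ magnetically dominated solution $F^*$ of \eqref{eq:ffe}. It is unique by Theorem \ref{thm:limit}.

Write $\nabla^\mu Q[F^\varepsilon]_{\mu\nu}=-\varepsilon f_\nu$, where $f=\dv\Tf$ is uniformly bounded. By \eqref{eq:lorentz}, $f$ annihilates $\ker F^\varepsilon$. The projection onto the kernel depends smoothly on $y_1$. Hence $|f(X_0)|\le C|G|$, where $G=F^\varepsilon-F^*$ and $X_0$ is the field in the proof of Theorem \ref{thm:limit}. The computation in Theorem \ref{thm:rel}, applied to $(F^\varepsilon,Q[F^\varepsilon])$ with this source, gives
\[
\frac d{dt}\int Q[G](N,X_0)\le C\|G\|_{L^2}^2+C\varepsilon\|G\|_{L^2}.
\]
Since $G(0)=0$, Gronwall's lemma gives the rate.
\end{proof}

\section{Stability of monopole magnetospheres}\label{sec:mono}

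The constant in Theorem \ref{thm:limit} grows with $t_1$. For the monopole we remove this growth by a better choice of the auxiliary velocity.

\subsection{Exact solutions and the auxiliary velocity}

Let $\gamma$ and $\eta$ be the metric and the area form of the unit sphere. We consider
\begin{equation}\label{eq:metric}
g=-dt^2+dr^2+R(r)^2\gamma,\qquad t\ge0,\ r\ge0,
\end{equation}
where $R$ is smooth, $R(0)>0$ and $0<c\le R'\le1$. The stellar surface is $\Gamma=\{r=0\}$, so $N=\partial_t$ and $n=\partial_r$.

\medskip\noindent
\textbf{Example 1.} The choice $R=R_0+r$ gives Minkowski space outside a ball of radius $R_0$.

\medskip\noindent
\textbf{Example 2.} Let $\varrho$ be the area radius of the Schwarzschild metric of mass $M$. That metric is $1-2M/\varrho$ times \eqref{eq:metric}, with
\[
dr=\frac{d\varrho}{1-2M/\varrho},\qquad R=\frac{\varrho}{\sqrt{1-2M/\varrho}},\qquad R'=\frac{1-3M/\varrho}{\sqrt{1-2M/\varrho}} .
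\]
The system \eqref{eq:ffe} is conformally invariant. So the force-free results below apply outside any star of radius greater than $3M$.

\medskip
Put $u=t-r$. Let $W(u,\cdot)$, $u\in\mathbb R$, be a smooth family of divergence-free vector fields on the unit sphere. Assume that, with norms taken in $\gamma$,
\[
|W|,\ |\partial_uW|,\ |\nabla^\gamma W|\le\mu,\qquad R(0)|W|<1 .
\]
The constant $\mu$ may be large. The last condition says that the surface moves slower than light. For $q\ne0$ define
\begin{equation}\label{eq:Fstar}
F^*=q\,(\eta-du\wedge i_W\eta),\qquad K=\partial_t+W,\qquad L=\partial_t+\partial_r,\qquad\underline L=\partial_t-\partial_r ,
\end{equation}
and take $F^b=F^*|_\Gamma$. These are the outgoing magnetically dominated solutions of Ref.~\cite{BGJ}. In Example 1, the choice $W=\Omega\partial_\phi$ gives \eqref{eq:michel}.

We record their properties. The form $F^*$ is closed because $W$ is divergence-free. It annihilates $K$ and $L$, and $\langle F^*,F^*\rangle=q^2/R^4$. The formula $J^\mu=|g|^{-1/2}\partial_\nu(|g|^{1/2}F^{\mu\nu})$ gives $J^*=-q\zeta R^{-2}L$, where $\zeta$ is the scalar curl of $W$ on the unit sphere. Hence $F^*$ is force-free. Since $J^*$ is null, \eqref{eq:Lambda} gives
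\begin{equation}\label{eq:LamM}
|\Lambda_Y|=|\zeta|\,|Y\cdot L|\le2\mu|Y\cdot L|\qquad\text{for }Y\in\ker F^* .
\end{equation}
The allowed fields are those which, on $\Gamma$, are nonnegative combinations of $K$ and $L$.

Set
\[
\lambda=4\mu+4,\qquad A(r)=1+\lambda+(\lambda+2)^2\mu^2R^2,\qquad a(r)=a_0e^{-\lambda r},
\]
where $a_0>0$ is so small that
\begin{equation}\label{eq:a0}
aA\le\tfrac12\min\{1,c/R\}\qquad\text{for all }r\ge0 .
\end{equation}
This is possible because $R$ grows at most linearly. Our auxiliary velocity is
\begin{equation}\label{eq:X}
X=(1-a)L+aK=\partial_t+\bv^*,\qquad \bv^*=(1-a)\partial_r+aW .
\end{equation}
It describes a fictitious flow that accelerates along the field lines towards the speed of light. Below, $\tr_3S$ is the spatial trace of $S$ and $\tr_2S$ is its trace on the spheres. Note that $\tr_3S\ge0$ on $\cC_\mhd$ and $\tr_3Q[G]=\frac12|G|^2$.

\begin{lemma}\label{lem:X}
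The field $X$ is allowed and future timelike, and $S(N,X)\ge\frac a2S(N,N)$ on $\cC_\mhd$. Moreover,
\begin{equation}\label{eq:coer}
\cD_X(S,\iota)\ge a\tr_3S
\end{equation}
on $\cC_\ff$. If $\partial_uW=0$, then \eqref{eq:coer} holds on $\cC_\mhd$.
\end{lemma}

\begin{proof}
By \eqref{eq:a0}, $1-|\bv^*|^2\ge2a-a^2(1+\mu^2R^2)\ge a$. Hence $X-\frac a2N$ is future causal, and the first claims follow from \eqref{eq:X} and \eqref{eq:dec}.

Let $e_1,e_2$ be an orthonormal frame tangent to the spheres. Let $d_{AB}$ be the components of the symmetric part of $\nabla^\gamma W$ in the corresponding $\gamma$-orthonormal frame. This matrix is trace-free. Then
\[
S:\nabla L=\frac{R'}R\tr_2S,\qquad S:\nabla K=\sum_{A,B}d_{AB}S(e_A,e_B)-S(L,\partial_uW).
\]
Since $\nabla a=-\lambda a\,\partial_r$ and $K-L=W-\partial_r$, we obtain
\begin{equation}\label{eq:def}
S:\nabla X=(1-a)\frac{R'}R\tr_2S+a\Big(\lambda S(\partial_r,\partial_r)-\lambda S(\partial_r,W)+\sum_{A,B}d_{AB}S(e_A,e_B)-S(L,\partial_uW)\Big).
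\end{equation}
By \eqref{eq:a0}, $(1-a)R'/R\ge aA$. By \eqref{eq:LamM} and $X\cdot L=-a$, we have $|\Lambda_X|\le2\mu a$. It suffices to check \eqref{eq:coer} on the generators of the cones.

Let $(S,\iota)=(Q[G],I[G])$. In terms of the electric and magnetic parts of $G$, put $G_r^2=E_r^2+B_r^2$ and $G_\perp^2=|\bE_\perp|^2+|\bB_\perp|^2$. The spatial block of $S$ is $\frac12|G|^2\,{\rm Id}-\bE\otimes\bE-\bB\otimes\bB$. Therefore
\[
\tr_2S=G_r^2,\qquad S(\partial_r,\partial_r)=\tfrac12(G_\perp^2-G_r^2),\qquad\Big|\sum d_{AB}S(e_A,e_B)\Big|\le\mu G_\perp^2,\qquad|\iota|\le\tfrac12|G|^2 .
\]
For a unit vector $e$ tangent to the spheres, both $|S(\partial_r,e)|$ and $|S(\partial_t,e)|$ are at most $G_rG_\perp$. The $g$-lengths of $W$ and $\partial_uW$ are at most $\mu R$. Hence
\[
a^{-1}\cD_X\ge\Big(A-\frac\lambda2-\mu\Big)G_r^2+\Big(\frac\lambda2-2\mu\Big)G_\perp^2-(\lambda+2)\mu R\,G_rG_\perp .
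\]
Here $\frac\lambda2-2\mu=2$, and the last term is at least $-G_\perp^2-\frac14(\lambda+2)^2\mu^2R^2G_r^2$. By the choice of $A$, $\cD_X\ge a|G|^2\ge a\tr_3S$.

Now let $\partial_uW=0$ and $(S,\iota)=(\Tf,0)$. Then \eqref{eq:def} involves only the spatial block of $S$. That block is positive semidefinite, so it is a sum of terms $z\otimes z$. The contribution of each term to $a^{-1}\cD_X$ is at least
\[
(A-\mu)|z_\perp|^2+\lambda z_r^2-\lambda\mu R|z_r||z_\perp|
\ge\big(A-\mu-\tfrac14\lambda^2\mu^2R^2\big)|z_\perp|^2+(\lambda-1)z_r^2\ge|z|^2 .\qedhere
\]
\end{proof}

\subsection{Stability and decay}

Recall from \eqref{eq:split} that $\wT(N,N)=\frac12|F-F^*|^2+(T-Q[F])(N,N)$, where both terms are nonnegative. The \emph{incoming energy density} of the data is $e_{\rm in}=\wT^0(N,L)$. For force-free data that differ from $F^*$ by $(\delta\bE,\delta\bB)$,
\[
e_{\rm in}=\tfrac12|\delta\bE+\partial_r\times\delta\bB|^2+\tfrac12(\delta B_r)^2 .
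\]
This vanishes for purely outgoing waves. We have $\wT^0(N,X)\le e_{\rm in}+a(1+\mu R)\wT^0(N,N)$. So $\mathcal E_0:=\int_{\Sigma_0}\wT^0(N,X)$ is finite if $e_{\rm in}$ is integrable and the energy of the data grows at most polynomially in $r$. In particular, it is finite for every perturbation of finite energy.

\begin{theorem}[Global stability]\label{thm:stab}
Let $(F,T)$ be a dissipative force-free solution, or let $\partial_uW=0$ and let $(F,T)$ be a dissipative RMHD solution. Then for a.e.\ $t>0$,
\begin{equation}\label{eq:stab}
\int_{\Sigma_t}a\,\wT(N,N)+\int_{\cM_t}a\,|F-F^*|^2\le2\mathcal E_0+4\int_{\Gamma_t}j .
\end{equation}
\end{theorem}

\begin{proof}
Since $\nabla(t+r)=-\underline L$, every nonincreasing $C^1$ function $w(t+r)$ that vanishes for large argument is a cutoff. Apply Corollary \ref{cor:loc} to the field \eqref{eq:X}, for which $|X\cdot N|=1$. Lemmas \ref{lem:gql} and \ref{lem:X} and \eqref{eq:split} give
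\[
\wT(N,X)\ge\tfrac a2\wT(N,N),\qquad \cD_X(\wT,\wI)\ge a\tr_3\wT\ge\tfrac a2|F-F^*|^2 .
\]
Let $w$ increase to $1$ along a sequence.
\end{proof}

The magnetization $\sigma$ of a pulsar wind compares the luminosity $P$ with the power that the star injects as matter. Dividing \eqref{eq:stab} by $t$ gives a force-free limit in which the initial data no longer appear.

\begin{corollary}[RMHD winds]\label{cor:wind}
In Example 1, let $F^*$ be Michel's field with $0<|\Omega|R_0<1$. Let $(F,T)$ be a global dissipative RMHD solution with $\mathcal E_0<\infty$ and $\limsup_{t\to\infty}t^{-1}\int_{\Gamma_t}j\le P/\sigma$, where $\sigma\ge1$. Then
\[
\limsup_{t\to\infty}\frac1t\int_{\cM_t}a\,|F-F^*|^2\le\frac{4P}\sigma .
\]
\end{corollary}

By the Cauchy--Schwarz inequality, the Poynting luminosity of such a wind, averaged over long times and over a fixed shell of radii, is $P(1+O(\sigma^{-1/2}))$. The constant depends only on $\Omega$, $R_0$ and the shell.

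To obtain a decay rate we combine $X$ with multiples of $L$. This follows the pattern of Morawetz's conformal multiplier \cite{Morawetz} and of the $r^p$ method of Dafermos and Rodnianski \cite{DR}. The combination is available here because $L\in\ker F^*$ and $\Lambda_L=0$.

\begin{theorem}[Asymptotic stability]\label{thm:decay}
Let $(F,T)$ be a dissipative force-free solution and let $r_1>0$. For a.e.\ $t\ge2r_1+2$,
\begin{equation}\label{eq:decay}
\int_{\Sigma_t\cap\{r\le r_1\}}a\,\wT(N,N)\le\frac{32}{c^2t^2}\int_{\Sigma_0\cap\{r\le2t\}}R^2e_{\rm in}.
\end{equation}
If $\int e_{\rm in}<\infty$, then $F(t)-F^*(t)\to0$ in $L^2_{\rm loc}$ as $t\to\infty$ outside a null set. If $\int R^pe_{\rm in}<\infty$ for some $p\in(0,2]$, then the left side of \eqref{eq:decay} is $O(t^{-p})$.
\end{theorem}

\begin{proof}
Choose a smooth function $\tau(u)$ with $\tau=0$ for $u\le0$, $0\le\tau'\le1$ and $\tau\ge u-1$. Set
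\[
Y=\tau^2X+bL,\qquad b(u,r)=\frac{4\tau R}c+\frac{4R^2}{c^2}.
\]
This field is allowed, future causal and in $\ker F^*$. Let $(S,\iota)\in\cC_\ff$, and put $S_1=S(L,L)\ge0$ and $S_2=S(L,\underline L)\ge0$. Since $S$ is trace-free, $\tr_2S=S_2$. Using $\nabla u=-L$, $\nabla r=\frac12(L-\underline L)$ and $\Lambda_L=0$, we find
\[
\cD_{bL}=\Big(\frac{b_r}2-b_u\Big)S_1+\Big(\frac{R'}Rb-\frac{b_r}2\Big)S_2 .
\]
The two coefficients are
\[
\frac{2R'\tau}c+\frac{4RR'}{c^2}-\frac{4R\tau'}c\ge2\tau,\qquad\frac{2R'\tau}c\ge2\tau .
\]
The vector $2\partial_t-X$ is future causal, so $S(L,X)\le S(L,2\partial_t)=S_1+S_2$. By \eqref{eq:prod} and Lemma \ref{lem:X},
\[
\cD_{\tau^2X}=\tau^2\cD_X-2\tau\tau'S(L,X)\ge-2\tau(S_1+S_2).
\]
Thus $\cD_Y\ge0$ on $\cC_\ff$.

For $t\in[k,k+1]$, $k\in\mathbb N$, apply Corollary \ref{cor:loc} to $Y$. Use a cutoff that equals $1$ for $t+r\le k+1+r_1$ and vanishes for $t+r\ge k+2+r_1$. On $\Sigma_0$ we have $Y=4R^2L/c^2$, and the cutoff vanishes for $r\ge2t$. On $\Sigma_t\cap\{r\le r_1\}$ we have $\tau\ge t/2$, so $\wT(N,Y)\ge\frac18t^2a\,\wT(N,N)$. This proves \eqref{eq:decay}. The remaining claims follow from $R\le R(0)+2t$ on $\{r\le 2t\}$ and from dominated convergence.
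\end{proof}

\begin{corollary}[Uniqueness]
Let $\partial_uW=0$. Then $F^*$ is the only stationary or time-periodic dissipative force-free field with these boundary data and $\int e_{\rm in}<\infty$.
\end{corollary}

\begin{proof}
The difference $F-F^*$ is periodic in time and tends to zero locally.
\end{proof}

A real star has no net magnetic flux, so the monopole is used in split form. Let $W=\Omega\partial_\phi$, and let $\mathbf m(u)$ be a unit vector that rotates with the star. Put $\psi=\mathbf m(u)\cdot\omega$ for $\omega\in S^2$, and $\chi^*=\operatorname{sign}\psi$. Then $K\psi=L\psi=0$, so $d\psi\wedge F^*=0$ and $\chi^*F^*$ is closed. This is the oblique split monopole of Ref.~\cite{Bogovalov}. The next result shows that it attracts every solution whose field lines keep their polarity, that is, do not reconnect across the current sheet.

\begin{corollary}[Split monopole]
Let $\widehat F$ satisfy \eqref{eq:wF} with boundary field $\chi^*F^*$. Suppose there is a measurable $\chi:\cM\to\{\pm1\}$ such that $(\chi\widehat F,T)$ is a dissipative force-free solution with boundary field $F^*$ and $\int e_{\rm in}<\infty$. Then, for every $r_1$, the $L^2$ norm of $\widehat F-\chi^*F^*$ on $\mathcal R_s=\{s\le u\le s+1,\ r\le r_1\}$ tends to zero as $s\to\infty$.
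\end{corollary}

\begin{proof}
With $G=\chi\widehat F-F^*$, we have $\widehat F-\chi^*F^*=(\chi-\chi^*)F^*+\chi G$. Let $\delta_s$ be the $L^2$ norm of $G$ on $\{s-1\le u\le s+2,\ r\le r_1+1\}$. By Theorem \ref{thm:decay}, $\delta_s\to0$.

For $s>1$, let $\varphi_1(u)\in[0,1]$ be smooth, supported in $(s-1,s+2)$ and equal to $1$ on $[s,s+1]$. Let $\varphi_2=(r_1+1-r)_+^2$. By \eqref{eq:wF},
\[
\int_\cM(\widehat F-\chi^*F^*)\wedge d(\psi\varphi_1\varphi_2\,du)=0 .
\]
We have $F^*\wedge d(\psi\varphi_1\varphi_2\,du)=q\psi\varphi_1\varphi_2'\,\eta\wedge dr\wedge du$. Also $(\chi^*-\chi)\psi=|\chi-\chi^*||\psi|$ and $\varphi_2'\le0$. Hence $\int_{\mathcal R_s}|\chi-\chi^*||\psi|\le C\delta_s$. The part of $\mathcal R_s$ where $|\psi|\le\delta_s^{1/2}$ has volume $O(\delta_s^{1/2})$. So $\int_{\mathcal R_s}|\chi-\chi^*|^2\le C\delta_s^{1/2}$, and the claim follows.
\end{proof}

\subsection{Global existence}

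It remains to show that the solutions in Theorem \ref{thm:decay} exist for all time. We use a separation argument, in the spirit of the duality methods of Refs.~\cite{Brenier,EL}. The inequality needed on the dual side turns out to be the one in Lemma \ref{lem:gql}.

\begin{theorem}\label{thm:exist}
Let $(F^0,T^0)\in L^2_{\rm loc}\times L^1_{\rm loc}$ be $\cG_\ff$-valued, with $\dv\bB^0=0$ and $\bB^0\cdot n=q/R(0)^2$ in the weak sense. Then there is a dissipative force-free solution on $[0,\infty)\times\Sigma$ with these data.
\end{theorem}

\begin{proof}
Let $\cS$ be the set of $\cG_\ff$-valued pairs $(F,T)\in L^2_{\rm loc}\times L^1_{\rm loc}$ that satisfy \eqref{eq:wF}. It is convex by Lemma \ref{lem:gql}. For an allowed $Y\in C_c^1(\cM)$, put
\[
\ell_Y(T)=\int_\cM T:\nabla Y-\int_{\Sigma_0}T^0(N,Y)+\int_\Gamma Q[F^*](n,Y).
\]
We seek a weak limit of elements of $\cS$ for which all $\ell_Y$ are nonpositive.

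Let $w_k(t+r)$ be a smooth nonincreasing cutoff that is positive exactly where $t+r<k$. Put $X_k=w_kX$, with $X$ from \eqref{eq:X}. Lemma \ref{lem:gql} with the auxiliary form $0$ shows that $(T,0)\in\cC_\ff$ on $\cS$. So Lemma \ref{lem:X} and \eqref{eq:prod} give
\begin{equation}\label{eq:bound}
\ell_{X_k}(T)\ge\int_\cM w_k\,a\,T(N,N)-C_k\qquad\text{on }\cS,
\end{equation}
where $C_k$ does not depend on the element of $\cS$.

\emph{Step 1: transported fields.} Let $Z$ be a smooth future timelike field that is allowed and satisfies $Z\cdot n>0$ on $\Gamma$. We construct $(F,Q[F])\in\cS$ such that
\begin{equation}\label{eq:step1}
\ell_{wZ}(Q[F])\le0\qquad\text{for all }0\le w\in C_c^\infty(\cM).
\end{equation}
Every past-directed integral curve of $Z$ ends on the Lipschitz hypersurface $\Sigma_0\cup\Gamma$, and $Z$ points inward along both pieces. So the flow of $Z/dt(Z)$ identifies $\cM$ with $[0,\infty)\times(\Sigma_0\cup\Gamma)$ in a locally bi-Lipschitz way.

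The pullbacks of $F^0$ to $\Sigma_0$ and of $F^*$ to $\Gamma$ together define a two-form on $\Sigma_0\cup\Gamma$. It is closed by the assumptions on $\bB^0$. Let $F$ be its pullback under the projection along the flow. Then $F$ satisfies \eqref{eq:wF} and $i_ZF=0$. Hence $I[F]=0$ and $(F,Q[F])\in\cS$. The choice $Z=X$ shows in particular that $\cS$ is not empty.

For $Y=wZ$ we have $\mathcal L_YF=0$. Along almost every flow line, this gives $Y\langle F,F\rangle=-2F_{\mu\lambda}F_\nu{}^\lambda\nabla^\mu Y^\nu$. Therefore
\[
Q[F]:\nabla Y=-\tfrac12\nabla_\mu\big(\langle F,F\rangle Y^\mu\big)=\nabla_\mu\big(Q[F]^{\mu\nu}Y_\nu\big).
\]
On $\Gamma$ we have $F=F^*$, since these forms have the same pullback and annihilate the transversal vector $Z$. Let $F'$ be the trace of $F$ on $\Sigma_0$. Integration along the flow lines gives
\[
\ell_Y(Q[F])=-\int_{\Sigma_0}(T^0-Q[F'])(N,Y).
\]
The forms $F'$ and $F^0$ have the same pullback to $\Sigma_0$, and $i_YF'=0$. By Lemma \ref{lem:flux}, the integrand equals $(T^0-2Q[F^0,F']+Q[F'])(N,Y)$. This is nonnegative by Lemma \ref{lem:gql} and \eqref{eq:dec}, which proves \eqref{eq:step1}.

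\emph{Step 2: $\inf_\cS\ell_Y\le0$ for each allowed $Y\in C_c^\infty(\cM)$.} Suppose first that $(\nu\otimes\nu):\nabla Y<0$ for a null vector $\nu$ at some point. Extend $\nu$ to a local null field. We have $(\nu\otimes\nu,0)\in\cC_\ff$, as one sees from $G=\nu\wedge e$ with a unit spacelike $e\perp\nu$. Adding large localized multiples of $\nu\otimes\nu$ to $T$ preserves $\cS$ and sends $\ell_Y$ to $-\infty$.

Otherwise, $Y\cdot\nu$ is nondecreasing along every future null geodesic with tangent $\nu$. Such a geodesic either leaves the support of $Y$ or reaches $\Gamma$, where $Y\cdot\nu\le0$. Hence $Y\cdot\nu\le0$ for all future null $\nu$, so $Y$ is future causal everywhere. Choose $k$ with $\operatorname{supp}Y\subset\{t+r<k\}$. For $\delta>0$, Step 1 applies to $Z=Y/w_k+\delta X$ and $w=w_k$. Together with \eqref{eq:bound}, it gives an element of $\cS$ with
\[
\ell_Y=\ell_{w_kZ}-\delta\ell_{X_k}\le\delta C_k .
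\]
Since $\delta$ is arbitrary, the claim follows.

\emph{Step 3: separation and compactness.} Choose smooth allowed test fields $Y_1,Y_2,\dots$ that include all the $X_k$, such that every allowed $C^1_c$ field is a $C^1$ limit of some of them with supports in one compact set. Fix $m$. If the convex set
\[
\{(\ell_{Y_1}(T),\dots,\ell_{Y_m}(T)):(F,T)\in\cS\}\subset\mathbb R^m
\]
did not meet $(-\infty,1/m)^m$, a separating hyperplane would give a convex combination $Y$ of $Y_1,\dots,Y_m$ with $\ell_Y\ge1/m$ on $\cS$. This contradicts Step 2. So there is $(F_m,T_m)\in\cS$ with $\ell_{Y_i}(T_m)<1/m$ for all $i\le m$.

By \eqref{eq:bound} and \eqref{eq:dec}, $T_m$ is bounded in $L^1_{\rm loc}(\cM)$. Since $|F_m|^2\le2T_m(N,N)$, the sequence $F_m$ is bounded in $L^2_{\rm loc}(\cM)$. A weak limit $(F,T)$ of a subsequence is $\cG_\ff$-valued by Lemma \ref{lem:gql}. It satisfies \eqref{eq:wF} and $\ell_{Y_i}(T)\le0$ for all $i$. By density it satisfies \eqref{eq:wT} with $j=0$.
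\end{proof}

By Theorem \ref{thm:limit}, this solution agrees with any magnetically dominated $C^1$ solution with the same data for as long as the latter exists.

\section{Conclusions}\label{sec:con}

Once its auxiliary variables depend on space and time, the linear description of admissible RMHD states in Refs.~\cite{WT1,WT2} becomes a relative energy with respect to force-free fields. This proves the force-free limit for a general equation of state. The auxiliary velocity along the field lines acts as a multiplier. Choosing it as in \eqref{eq:X} shows that Michel's monopole and its outgoing generalizations are globally asymptotically stable, and that highly magnetized RMHD winds obey Michel's spin-down law in the mean.

Several questions are not settled here. We do not prove that smooth solutions stay smooth, that dissipative solutions are unique, or that $T=Q[F]$ in Theorem \ref{thm:exist}. Corollary \ref{cor:wind} applies to global RMHD solutions but does not construct them. The stability proof uses uniform magnetic flux on the star, which excludes dipoles. It also uses $R'>0$, which excludes black holes, where light is trapped. For the split monopole, reconnection is excluded by hypothesis.

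\begin{thebibliography}{99}
\small
\bibitem{Andersson} N. Andersson, I. Hawke, T. Celora and G.L. Comer, The physics of non-ideal general relativistic magnetohydrodynamics, arXiv:2108.08732.
\bibitem{BKR} V.S. Beskin, I.V. Kuznetsova and R.R. Rafikov, On the MHD effects on the force-free monopole outflow, \emph{Mon. Not. R. Astron. Soc.} 299 (1998), 341.
\bibitem{BZ} R.D. Blandford and R.L. Znajek, Electromagnetic extraction of energy from Kerr black holes, \emph{Mon. Not. R. Astron. Soc.} 179 (1977), 433.
\bibitem{Bogovalov} S.V. Bogovalov, On the physics of cold MHD winds from oblique rotators, \emph{Astron. Astrophys.} 349 (1999), 1017.
\bibitem{Brenier} Y. Brenier, Solution by convex minimization of the Cauchy problem for hyperbolic systems of conservation laws with convex entropy, arXiv:1710.03754.
\bibitem{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, \emph{Comm. Math. Phys.} 305 (2011), 351.
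\bibitem{BGJ} T.D. Brennan, S.E. Gralla and T. Jacobson, Exact solutions to force-free electrodynamics in black hole backgrounds, \emph{Class. Quantum Grav.} 30 (2013), 195012.
\bibitem{CR} F. Carrasco and O. Reula, Covariant hyperbolization of force-free electrodynamics, \emph{Phys. Rev. D} 93 (2016), 085013.
\bibitem{Dafermos} C.M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979), 167.
\bibitem{DR} M. Dafermos and I. Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, arXiv:0910.4957.
\bibitem{DiPerna} R.J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 28 (1979), 137.
\bibitem{EL} T. Eiter and R. Lasarzik, Existence of energy-variational solutions to hyperbolic conservation laws, arXiv:2211.12307.
\bibitem{Godunov} S.K. Godunov, Symmetric form of the equations of magnetohydrodynamics, \emph{Numer. Methods Mech. Contin. Media} 1 (1972), 26.
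\bibitem{GJ} P. Goldreich and W.H. Julian, Pulsar electrodynamics, \emph{Astrophys. J.} 157 (1969), 869.
\bibitem{GrJa} S.E. Gralla and T. Jacobson, Spacetime approach to force-free magnetospheres, \emph{Mon. Not. R. Astron. Soc.} 445 (2014), 2500.
\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 58 (1975), 181.
\bibitem{Komissarov} S.S. Komissarov, Time-dependent, force-free, degenerate electrodynamics, \emph{Mon. Not. R. Astron. Soc.} 336 (2002), 759.
\bibitem{Lyutikov} M. Lyutikov, Electromagnetic power of merging and collapsing compact objects, \emph{Phys. Rev. D} 83 (2011), 124035.
\bibitem{Michel} F.C. Michel, Rotating magnetospheres: an exact 3-D solution, \emph{Astrophys. J.} 180 (1973), L133.
\bibitem{Mizuno} M. Mizuno, Continuation of force-free electrodynamics upon the loss of magnetic dominance, arXiv:2606.28317.
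\bibitem{Morawetz} C.S. Morawetz, The limiting amplitude principle, \emph{Comm. Pure Appl. Math.} 15 (1962), 349.
\bibitem{Petri} J. P\'etri, The pulsar force-free magnetosphere linked to its striped wind: time-dependent pseudo-spectral simulations, arXiv:1205.0889.
\bibitem{PM} H.P. Pfeiffer and A.I. MacFadyen, Hyperbolicity of force-free electrodynamics, arXiv:1307.7782.
\bibitem{RS} T. Ruggeri and A. Strumia, Main field and convex covariant density for quasi-linear hyperbolic systems. Relativistic fluid dynamics, \emph{Ann. Inst. H. Poincar\'e A} 34 (1981), 65.
\bibitem{WS} K. Wu and C.-W. Shu, Geometric quasilinearization framework for analysis and design of bound-preserving schemes, \emph{SIAM Rev.} 65 (2023), 1031.
\bibitem{WT1} K. Wu and H. Tang, Admissible states and physical-constraints-preserving schemes for relativistic magnetohydrodynamic equations, \emph{Math. Models Methods Appl. Sci.} 27 (2017), 1871.
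\bibitem{WT2} K. Wu and H. Tang, On physical-constraints-preserving schemes for special relativistic magnetohydrodynamics with a general equation of state, \emph{Z. Angew. Math. Phys.} 69 (2018), 84.
\bibitem{YZ} H. Yang and F. Zhang, Stability of force-free magnetospheres, arXiv:1406.4602.
\bibitem{ZMP} F. Zhang, S.T. McWilliams and H.P. Pfeiffer, Stability of exact force-free electrodynamic solutions and scattering from spacetime curvature, arXiv:1501.05394.
\end{thebibliography}

\end{document}
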